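\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Cb}{\overline{\mathbb C}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Preparation in arbitrary codimension]{A Preparation Theorem
for foliations of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every germ of singular holomorphic foliation, of any dimension
and codimension, is defined in suitable coordinates by a form which is a monic
polynomial in one variable, of degree equal to the multiplicity. Neither the
degree nor the number of variables can be improved. This extends Loray's theorem
for codimension one foliations. We also prepare vector fields in any dimension
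up to conjugacy, and we show that distributions of rank $p$ and corank $q$ can
all be prepared, integrable or not, exactly when $pq\le p+q$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(z,w)$, with $z=(z_1,\ldots,z_n)$, be coordinates on $\C^{n+1}$, and write
$n+1=p+q$ with $p,q\ge1$. A non-zero germ of holomorphic $q$-form $\Theta$ is
\emph{decomposable} if its value at each point is a product of $q$ linear forms.
Away from the zeros of $\Theta$, its kernel is then a distribution $\mathcal D$
of rank $p$ and corank $q$. We call $\Theta$ \emph{integrable} if, in addition,
$\mathcal D$ is tangent to a foliation $\mathcal F$. We say that $\Theta$
\emph{defines} $\mathcal D$, or $\mathcal F$, when its coefficients have no
common factor. Such a form is unique up to a unit, and its order $\nu$ at the
origin is the \emph{multiplicity}. A form or a vector field is
\emph{$w$-polynomial} if its coefficients lie in $\C\{z\}[w]$.

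Split $z=(x,y)\in\C^p\times\C^{q-1}$, put $dy=dy_1\wedge\cdots\wedge dy_{q-1}$,
and let $g$ be the coefficient of $dy\wedge dw$ in $\Theta$. The central result
of this paper is the following.

\begin{theorem}\label{T:prep}
Let $\Theta$ be an integrable $q$-form such that $g(0,w)$ has finite order $k$
at $w=0$. There exist a unique analytic change of coordinates
$$\Psi(x,y,w)=(x,\psi(x,y,w)),\qquad \Psi=\id\ \text{ on }\{x=0\},$$
and a unique unit $v$ such that
$$v\,\Psi_*\Theta=w^k\,dy\wedge dw+w^{k-1}\Theta_{k-1}+\cdots+\Theta_0,$$
where the $\Theta_j$ are $q$-forms in $dz,dw$ with coefficients in $\C\{z\}$.
Uniqueness holds even among formal power series; thus any formal solution
converges.
\end{theorem}

The case $k=0$ is the Frobenius Theorem, and the restriction of the formula to
$\{x=0\}$ is the Weierstrass preparation of $g(0,y,w)$. When $q=1$ there is no
$y$, and only $w$ is changed. The existence part is then, up to a translation
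of $w$, the Preparation Theorem of F.~Loray \cite[Theorem~1]{Lo}, itself an
analogue of N.~Levinson's theorem for functions \cite{Le}. Uniqueness is not
addressed in that theorem.

We follow Loray's idea of gluing the germ to a model at infinity, so as to get
a neighborhood of a rational curve. In codimension one the gluing preserves
$z$, and the result is visibly a $\Cb$-bundle, where $\Cb=\C\cup\{\infty\}$.
In higher codimension the fibration has to be recovered from K.~Kodaira's
deformation theorem \cite{Ko}, which plays the part that V.~I.~Savelev's theorem
\cite{Sa} plays for planar vector fields in \cite{Lo}. We state the outcome in
Section~\ref{S:fol} as a non-linear Birkhoff factorization, which then serves
for all our models. The existence statements of this paper hold in the real
analytic setting as well.

In Theorem~\ref{T:prep} we always have $k\ge\nu$. Equality is out of reach when
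the singularity is \emph{dicritical}, that is, when the initial part of $\Theta$
is annihilated by the radial vector field. A different model at infinity handles
this case, and we obtain a statement with no hypothesis.

\begin{theorem}\label{T:mult}
Every germ of singular foliation of codimension $q$ and multiplicity $\nu$ is
defined, in suitable analytic coordinates, by a form
$$w^\nu\,\Omega+w^{\nu-1}\Theta_{\nu-1}+\cdots+\Theta_0,$$
where $\Omega$ is a product of $q$ coordinate differentials and the $\Theta_j$
have coefficients in $\C\{z\}$.
\end{theorem}

For dicritical foliations this improves on the degree given by \cite{Lo}, even
in codimension one. In the plane, and under genericity assumptions, analytic
normal forms were obtained by L.~Ortiz-Bobadilla, E.~Rosales-Gonz\'alez and
S.~M.~Voronin in both the dicritical \cite{ORV1} and the non dicritical
\cite{ORV2} cases.

One might hope for a smaller degree. One might also hope for more variables,
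since W.~Kucharz proved that any analytic function can be made polynomial in
\emph{two} variables \cite{Ku}. Both hopes fail in every dimension and
codimension (Section~\ref{S:sharp}).

\begin{theorem}\label{T:sharp}
Let $p,q\ge1$. Among germs of foliations of dimension $p$ and codimension $q$,
there is
\begin{enumerate}
\item for each $\nu\ge1$, one of multiplicity $\nu$ which is not defined, in any
coordinates, by a $w$-polynomial form of degree $<\nu$;
\item one which is not defined, in any coordinates, by a form polynomial in two
of the variables.
\end{enumerate}
\end{theorem}

For $p=q=1$, item (2) follows from the work of Y.~Genzmer and L.~Teyssier on
non algebraic saddle-nodes \cite{GeTe}.

For vector fields no unit is needed, as we show in Section~\ref{S:vect}.

\begin{theorem}\label{T:vect}
Let $X=f_1\partial_{z_1}+\cdots+f_n\partial_{z_n}+g\,\partial_w$ be a germ of
holomorphic vector field such that $f_1(0,w)$ has finite order $k$ at $w=0$.
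There exists a unique analytic change of coordinates $\Psi$, equal to the
identity on $\{z_1=0\}$, such that
$$\Psi_*X=w^k\partial_{z_1}+w^{k-1}X_{k-1}+\cdots+X_0,$$
where the vector fields $X_j$ have coefficients in $\C\{z\}$. Uniqueness holds
even among formal power series.
\end{theorem}

\begin{corollary}\label{C:vect}
Let $X$ vanish at the origin to order $\nu\ge1$.
\begin{enumerate}
\item If the initial part of $X$ is not collinear with the radial vector field,
then Theorem~\ref{T:vect} applies in suitable coordinates with $k=\nu$. In
particular, a vector field with non scalar linear part is analytically
conjugate to
$$(w+f_1(z))\partial_{z_1}+f_2(z)\partial_{z_2}+\cdots+f_n(z)\partial_{z_n}
+g(z)\partial_w .$$
\item Otherwise it applies with $k=\nu+1$. For all $n\ge1$ and $\nu\ge2$, some
such $X$ is not conjugate to any $w$-polynomial vector field of degree $\le\nu$.
\end{enumerate}
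\end{corollary}

For $n=1$, the Li\'enard form in (1) is due to E.~Str\'o\.zyna and
H.~\.Zo\l\k{a}dek in the nilpotent case \cite{StZo1}, and to Loray in general
\cite[Theorem~4]{Lo}. In higher dimension, the reduction to the finer Takens
normal form may diverge \cite{StZo2}, and L.~Stolovitch and F.~Verstringe prove
convergence to a nilpotent normal form under a Bruno-type condition
\cite{StVe}. The form in (1) has more free coefficients than those, but it
requires no condition.

It remains to ask whether integrability is needed at all.

\begin{theorem}\label{T:dist}
For $p,q\ge1$, the following are equivalent:
\begin{enumerate}
\item every germ of singular distribution of rank $p$ and corank $q$ is defined,
in suitable analytic coordinates, by a $w$-polynomial form;
\item $pq\le p+q$, that is, $p=1$, or $q=1$, or $p=q=2$.
\end{enumerate}
\end{theorem}

Thus any $1$-form can be prepared, provided that all the coordinates are allowed
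to change. Section~\ref{S:dist} gives an explicit bound for the degree in that
case, and shows that no bound in terms of the multiplicity exists. We do not
determine the best degree for non integrable distributions.

\section{Preparation Theorem for codimension $q$ foliations}\label{S:fol}

We begin with the gluing construction, and then prove Theorems~\ref{T:prep}
and~\ref{T:mult}. Fix $r>0$. In the line $L=\{0\}\times\Cb$ of $\C^n\times\Cb$,
consider the closed discs and the circle
$$\Delta_0=\{|w|\le r\},\qquad\Delta_\infty=\{|w|\ge r\},\qquad C=\{|w|=r\}.$$
We write $h=O(w^j)$ when $w^{-j}h$ is holomorphic in a neighborhood of
$\Delta_\infty$ in $\C^n\times\Cb$. For maps, forms and vector fields, this
refers to each coefficient in the coordinates $(z,w)$. By Liouville's Theorem,
a function holomorphic near $\Delta_0$ which agrees near $C$ with some $O(w^j)$
is a $w$-polynomial of degree $\le j$. It is zero if $j<0$.

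Let $G$ be the group of germs of biholomorphisms of $\C^{n+1}$ along $C$ which
fix $C$ pointwise. Let $G_+$ be the subgroup of those which extend as germs of
biholomorphisms along $\Delta_0$. Let $G_-$ be the subgroup of those which extend
as germs of biholomorphisms along $\Delta_\infty$ and have the form
$\id+O(w^{-1})$. For $\Phi=(Z,W)\in G$, put
$$A_\Phi(w)=\frac{\partial Z}{\partial z}(0,w)\in\mathrm{GL}_n(\C).$$
We call $\Phi$ \emph{admissible} if the holomorphic vector bundle on $L$ with
transition matrix $A_\Phi$ is trivial. This is the case if $A_\Phi$ is
holomorphic and invertible on $\Delta_0$. It is also the case if $A_\Phi$ is
triangular and its diagonal entries have winding number zero along $C$, because
the bundle is then an iterated extension of trivial line bundles and
$H^1(L,\mathcal O)=0$.

\begin{lem}\label{L:fact}
An admissible $\Phi$ factors uniquely as $\Phi=\Phi_-\circ\Phi_+$ with
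$\Phi_\pm\in G_\pm$. If $\Phi$ preserves a coordinate $z_i$, so does $\Phi_+$.
If $\Phi$ is the identity on a linear subspace containing the $w$-axis, so is
$\Phi_+$.
\end{lem}

\begin{proof}
Take $r_1<r<r_2$ close to $r$, then $\varepsilon$ small, and put
$V=\{|z|<\varepsilon,\ r_1<|w|<r_2\}$. Glue the open sets
$$\{|z|<\varepsilon,\ |w|<r_2\}\qquad\text{and}\qquad
\Phi(V)\cup\{|z|<\varepsilon,\ r<|w|\le\infty\}$$
by $\Phi|_V$. The graph of $\Phi|_V$ is closed in their product, so the result
is a Hausdorff complex manifold $M$. It contains $L$, and the normal bundle
$\mathcal N$ of $L$ is trivial by assumption.

Kodaira's theorem \cite{Ko} states that a compact submanifold $L$ with
$H^1(L,\mathcal N)=0$ belongs to an analytic family of compact submanifolds,
with smooth base, whose tangent space at $L$ is mapped isomorphically onto
$H^0(L,\mathcal N)$. Since $\mathcal N$ is trivial, the natural map from the
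total space of this family to $M$ is a local biholomorphism along $L$, hence an
isomorphism of germs along $L$. All the fibres are Riemann spheres, so the
family is locally trivial by the theorem of Fischer and Grauert \cite{FiGr}.
We get an isomorphism $F:(M,L)\to(\C^n\times\Cb,L)$, which we may take to be the
identity on $L$.

Denote by $\Phi_+$ and $\Phi_-^{-1}$ the expressions of $F$ in the two charts.
Then $\Phi=\Phi_-\circ\Phi_+$ and $\Phi_+\in G_+$. Write $\Phi_-=(Z,W)$. The
polar set of $W$ is a graph over $z$. Composing $F$ with a family of M\"obius
transformations in $w$, equal to the identity for $z=0$, we move it to
$\{w=\infty\}$. Then
$$Z=\varphi(z)+O(w^{-1}),\qquad W=a(z)w+b(z)+O(w^{-1}),$$
where $\varphi$ is invertible, $a(0)=1$ and $b(0)=0$. Composing $F$ with
$(\varphi(z),a(z)w+b(z))$, we obtain $\Phi_-\in G_-$.

The other assertions follow from Liouville's Theorem. It gives
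$G_+\cap G_-=\{\id\}$, hence uniqueness. If $z_i\circ\Phi=z_i$, then
$z_i\circ\Phi_+^{-1}-z_i=z_i\circ\Phi_--z_i$ is $O(w^{-1})$, hence zero. On a
subspace where $\Phi=\id$, the map $\Phi_+-\id=\Phi_-^{-1}-\id$ vanishes for the
same reason.
\end{proof}

\begin{prop}\label{P:transfer}
Let $\Phi$ be admissible and put $\Psi=\Phi_+$. Let $\Theta$ be a holomorphic
form near $\Delta_0$, and let $\Theta_\infty$ be a form with coefficients in
$\C[z,w,w^{-1}]$, of degree $\le d$ in $w$. Assume that
$$\Theta=u\,\Phi^*\Theta_\infty\quad\text{near }C,$$
where $u$ is a non vanishing function with winding number zero along $C$. Then,
for some unit $v$, the form $v\,\Psi_*\Theta$ is $w$-polynomial and equals
$\Theta_\infty+O(w^{d-1})$. The same holds for vector fields, with $v=1$ if
$u=1$.
\end{prop}

\begin{proof}
The Laurent expansion in $w$ of $\log(u\circ\Psi^{-1})$ gives a unique splitting
$u\circ\Psi^{-1}=u_+u_-$, where $u_+$ is a unit near $\Delta_0$ and
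$u_-=1+O(w^{-1})$ is a unit near $\Delta_\infty$. Near $C$ we have
$$u_+^{-1}\,\Psi_*\Theta=u_-\,\Phi_-^*\Theta_\infty .$$
The left-hand side is holomorphic near $\Delta_0$. Since $\Phi_-$ is
$\id+O(w^{-1})$ and its Jacobian matrix is $I+O(w^{-1})$, the right-hand side is
$\Theta_\infty+O(w^{d-1})$. We conclude by Liouville's Theorem, with
$v=u_+^{-1}$. The argument is identical for vector fields.
\end{proof}

If $\Phi$ and $u$ commute with complex conjugation, then so do $\Psi$ and $v$,
by uniqueness of the two factorizations. Starting from real data, all the choices
made in the existence proofs below can be made real. This settles the real
analytic setting.

\begin{proof}[Proof of Theorem~\ref{T:prep}]
Choose $r$ so that $\Theta$ is holomorphic near $\Delta_0$ and $g(0,w)\ne0$ for
$0<|w|\le r$. Near $C$, the foliation is regular and transverse to $\{x=0\}$.
It therefore has unique first integrals $(Y,W)$ near $C$ which equal $(y,w)$ on
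$\{x=0\}$. The map $\Phi=(x,Y,W)$ belongs to $G$. It is admissible, because
$A_\Phi$ is triangular with $1$'s on the diagonal. We have
$$\Theta=u\,\Phi^*(w^k\,dy\wedge dw)$$
for a non vanishing function $u$, since the two forms have the same kernel.
Restricting to $\{x=0\}$, we find $u=g(0,w)/w^k$ on $C$, and this has winding
number zero. Proposition~\ref{P:transfer} gives the required form. By
Lemma~\ref{L:fact}, $\Psi=\Phi_+$ preserves $x$ and is the identity on $\{x=0\}$.

For uniqueness, let $(\Psi_i,v_i)$, $i=1,2$, be two formal solutions. Let $g_i$
be the coefficient of $dy\wedge dw$ in $v_i(\Psi_i)_*\Theta$. It is monic of
degree $k$ in $w$ and equals $v_ig$ on $\{x=0\}$, so it is a Weierstrass
polynomial. With $\eta=(y,w)$, the kernel of $v_i(\Psi_i)_*\Theta$ is given by a
system
$$g_i\,d\eta=P_i\,dx .$$
Up to sign, the entries of the matrix $P_i$ are other coefficients of the form,
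so they have degree $<k$ in $w$. Write $\chi=\Psi_2\circ\Psi_1^{-1}=(x,\eta+h)$;
the components of $h$ lie in the ideal $(x)$. As $\chi$ sends the first system to
the second,
$$(g_2\circ\chi)\,\big(P_1+\partial_\eta h\cdot P_1+g_1\,\partial_xh\big)
=g_1\,(P_2\circ\chi).$$
If $h\equiv0$ modulo $(x)^m$, it follows that
$$g_1g_2\,\partial_xh+(g_2P_1-g_1P_2)\equiv0\pmod{(x)^m}.$$
The term in parentheses has degree $<2k$. Hence $\partial_xh$ is the quotient of
the left-hand side in the formal Weierstrass division by $g_1g_2$. This division
is $\C[[z]]$-linear, so $\partial_xh\equiv0$ modulo $(x)^m$, and $h\equiv0$
modulo $(x)^{m+1}$. By induction $h=0$. Finally, the Weierstrass polynomials
$g_1$ and $g_2$ differ by the unit $v_1/v_2$, so $v_1=v_2$.
\end{proof}

If some $y_j$ is a first integral, then it is preserved by $\Phi$, hence by
$\Psi$. So Theorem~\ref{T:prep} also applies to analytic families, without
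changing the parameters.

\begin{proof}[Proof of Theorem~\ref{T:mult}]
Let $\Theta$ define the foliation. Write it as a sum
$\Theta^{(\nu)}+\Theta^{(\nu+1)}+\cdots$ of forms with homogeneous coefficients,
and let $R$ be the radial vector field.

Suppose that $i_R\Theta^{(\nu)}\not\equiv0$. Choose linear coordinates in which
this form is non-zero at $(z,w)=(0,1)$. Then the coefficient of some monomial
containing $dw$ has order $\nu$ along the $w$-axis. After permuting the $z_i$,
Theorem~\ref{T:prep} applies with $k=\nu$.

Suppose now that $i_R\Theta^{(\nu)}\equiv0$. Choose linear coordinates such that
$\Theta^{(\nu)}(0,1)\neq0$. This value has no term containing $dw$. So we can
split $z=(x,y)$, this time in $\C^{p-1}\times\C^q$, in such a way that its
coefficient $c$ on $\Omega=dy_1\wedge\cdots\wedge dy_q$ is non-zero. Consider the
blow-up chart $\pi(s,t,w)=(sw,tw,w)$. We have
$$\pi^*\Theta^{(m)}=w^{m+q}\alpha_m+w^{m+q-1}dw\wedge\beta_m,$$
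where $\alpha_m$ and $\beta_m$ are the restrictions of $\Theta^{(m)}$ and
$i_R\Theta^{(m)}$ to $\{w=1\}$, written in the variables $(s,t)$. Since
$\beta_\nu=0$, the form $\Theta'=w^{-\nu-q}\pi^*\Theta$ is holomorphic. Its
coefficient on $dt_1\wedge\cdots\wedge dt_q$ equals $c$ at the origin. It
therefore defines a regular foliation there, transverse to $\{s=0,\ w=0\}$.

The leaf through the origin contains a curve $\{s=0,\ t=\tau(w)\}$ with
$\tau(0)=0$. After the change $y\mapsto y-w\tau(w)$, which is tangent to the
identity, we may assume that $\tau=0$. By the Frobenius Theorem,
$$\Theta'=U\,dT_1\wedge\cdots\wedge dT_q,$$
where $U$ is a unit, $T(0,0,w)=0$, and $\partial T/\partial t$ is invertible at
the origin. For small $r$, the map
$$\Phi(x,y,w)=\big(x,\ w\,T(x/w,y/w,w),\ w\big)$$
belongs to $G$. It is admissible, because $A_\Phi(w)$ is the Jacobian matrix of
$(s,t)\mapsto(s,T)$ at $(0,0,w)$, which is holomorphic and invertible on
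$\Delta_0$. Near $C$ we have $\Theta=U(x/w,y/w,w)\,\Phi^*\Theta_\infty$, where
$$\Theta_\infty=w^{\nu+q}\,d\Big(\frac{y_1}w\Big)\wedge\cdots\wedge
d\Big(\frac{y_q}w\Big)=w^\nu\Omega+O(w^{\nu-1}).$$
Since $U(0,0,w)$ does not vanish on $\Delta_0$, Proposition~\ref{P:transfer}
applies with $d=\nu$ and completes the proof.
\end{proof}

\section{Preparation Theorem for vector fields}\label{S:vect}

\begin{proof}[Proof of Theorem~\ref{T:vect}]
For small $r$, both $X$ and $X_\infty=w^k\partial_{z_1}$ are transverse to
$\{z_1=0\}$ along $C$. Following their flows from this hyperplane, we obtain
$\Phi\in G$ such that $\Phi=\id$ on $\{z_1=0\}$ and $X=\Phi^*X_\infty$. The
matrix $A_\Phi$ is triangular, with diagonal $(w^k/f_1(0,w),1,\ldots,1)$, so
$\Phi$ is admissible. Existence follows from Proposition~\ref{P:transfer} and
Lemma~\ref{L:fact}.

Consider two formal solutions, leading to vector fields $X'$ and $X''$. These are
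conjugate by some $\chi=\id+h$ with $h\equiv0$ modulo $(z_1)$, so that
$X''\circ\chi=X'+Dh\cdot X'$. A change of coordinates equal to the identity on
$\{z_1=0\}$ multiplies $f_1(0,w)$ by a unit. Hence the first component $P$ of
$X'$ is a Weierstrass polynomial of degree $k$. If $h\equiv0$ modulo $(z_1)^m$,
then
$$P\,\partial_{z_1}h+(X'-X'')\equiv0\pmod{(z_1)^m},$$
and $X'-X''$ has degree $<k$. Division by $P$ gives $\partial_{z_1}h\equiv0$
modulo $(z_1)^m$, so $h\equiv0$ modulo $(z_1)^{m+1}$. By induction $h=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:vect}]
In case (1), choose linear coordinates in which the initial part of $X$ has a
non-zero $\partial_{z_1}$-component at $(0,1)$. Then $k=\nu$.

In case (2), the initial part is $HR$, where $H$ is homogeneous of degree
$\nu-1$. Choose linear coordinates with $H(0,1)\ne0$, and write
$f_1(0,w)=cw^{\nu+1}+\cdots$. Take $z_1-\lambda w^2$ as new first coordinate.
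Along the new $w$-axis, the first component of $X$ is
$(c-\lambda H(0,1))w^{\nu+1}+\cdots$. Hence $k=\nu+1$ for generic $\lambda$.

Finally, for $\nu\ge2$, consider on $\C\times\C^n$ the vector field
$$X=(x^\nu+x^{2\nu-1})\,\partial_x
+\sum_{j=1}^n(x^{\nu-1}y_j+y_j^{\nu+1})\,\partial_{y_j}.$$
It has an isolated zero, and its initial part is $x^{\nu-1}R$. Suppose that it is
$w$-polynomial of degree $\le\nu$ in some coordinates. Along the $w$-axis it then
coincides with its initial part, so it equals $cw^\nu\partial_w$. Here $c\ne0$,
since the zero is isolated. Thus the axis is invariant, and $x$ restricts to a
coordinate on it. The $1$-form dual to $X$ on this curve is
$$\frac{dw}{c\,w^\nu}=\frac{dx}{x^\nu(1+x^{\nu-1})}.$$
The left-hand side has residue $0$ and the right-hand side has residue $-1$,
which is a contradiction.
\end{proof}

\section{Preparation Theorem for non integrable distributions}\label{S:dist}

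Here we prove that (2) implies (1) in Theorem~\ref{T:dist}. Distributions of
rank $1$ are integrable, so only the cases $q=1$ and $p=q=2$ remain.

Let $\theta$ be a non-zero germ of $1$-form, and let $\rho$ be the largest
integer such that $\theta\wedge(d\theta)^\rho\not\equiv0$. Choose as $w$-axis a
smooth curve which is neither tangent to $\ker\theta$ everywhere nor contained in
the zero set of $\theta\wedge(d\theta)^\rho$. A generic small parabola
$w\mapsto aw+bw^2$ will do, since its position and velocity at $w=1$ can be
prescribed. The coefficient $g$ of $dw$ in $\theta$ then has finite order $k$
along the axis.

Along the punctured axis, $dz$ identifies $\ker\theta$ with $\C^n$. The
restriction of $d\theta/g$ to $\ker\theta$ thus becomes an alternating form
$\kappa(w)$ of rank $2\rho$, meromorphic at $w=0$. A change $z\mapsto B(w)z$,
with $B\in\mathrm{GL}_n(\C\{w\})$, acts on $\kappa$ by congruence. By the
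classification of alternating forms over a principal ideal domain
\cite[\S5]{Bo}, we may assume that
$$z=(x,y,t)\in\C^\rho\times\C^\rho\times\C^{n-2\rho},\qquad
\kappa=\sum_{i=1}^\rho w^{e_i}\,dx_i\wedge dy_i,\qquad e_i\in\mathbb Z .$$
The next lemma is a holomorphic version of the standard neighborhood theorem for
transverse curves in contact geometry \cite[\S2.5]{Ge}.

\begin{lem}\label{L:darboux}
For small $r$, there is $\Phi\in G$ with $A_\Phi=I$ which sends $\ker\theta$ to
the kernel of
$$\alpha_0=dw+\sum_{i=1}^\rho w^{e_i}x_i\,dy_i .$$
\end{lem}

\begin{proof}
We work near $C$ with $\alpha=\theta/g=dw+\sum R_i\,dz_i$. We make successive
changes of coordinates in $G$, all with $A_\Phi=I$; these do not affect $\kappa$.
Replacing $w$ by $w+\sum R_i(0,w)z_i$, we get $\alpha=dw$ at the points of $C$.

Near $C$, the restriction of $d\alpha$ to $\ker\alpha$ has constant rank $2\rho$.
By Cartan's theorem on characteristics \cite[Chapter~II]{BCG}, its kernel is
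tangent to a regular foliation, and $\ker\alpha$ is invariant under the vector
fields tangent to this foliation. At the points of $C$, the foliation is spanned
by the $\partial_{t_j}$. Replace $(x,y,w)$ by the first integrals which agree with
them on $\{t=0\}$. Then $\alpha$ is, up to a unit, the pull-back of its
restriction to $\{t=0\}$. So we may assume that $n=2\rho$.

At the points of $C$, the form $\alpha-\alpha_0$ vanishes, and its differential
vanishes on $\ker dw$. Hence
$$\alpha-\alpha_0=\sum S_{ij}(w)\,z_i\,dz_j+O(|z|)\,dw+O(|z|^2)$$
with $S$ symmetric. Replacing $w$ by $w+\frac12\sum S_{ij}z_iz_j$, we get $S=0$.

We conclude by Gray's argument. For $0\le s\le1$, the form
$\alpha_s=\alpha_0+s(\alpha-\alpha_0)$ is a contact form near $C$. So there is a
unique holomorphic vector field $V_s$ in $\ker\alpha_s$ such that
$i_{V_s}d\alpha_s+\alpha-\alpha_0$ vanishes on $\ker\alpha_s$. As $dw=O(|z|)$ on
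$\ker\alpha_s$, we have $V_s=O(|z|^2)$. The flow of $V_s$ is therefore defined
near $C$ up to time $1$, and is tangent to the identity along $C$. It carries
$\ker\alpha_0$ to $\ker\alpha$.
\end{proof}

We now have $\theta=u\,\Phi^*(w^k\alpha_0)$, with $u=g(0,w)/w^k$ on $C$.
Proposition~\ref{P:transfer} gives the case $q=1$ in the following form.

\begin{thm}\label{T:pfaff}
Up to a unit and an analytic change of coordinates, $\theta$ is $w$-polynomial of
degree at most $k+\max(0,e_1,\ldots,e_\rho)$.
\end{thm}

This degree cannot be bounded in terms of the multiplicity. On $\C^3$, take
$$\theta=dx_3+a\,dx_2,\qquad
\frac{\partial a}{\partial x_1}=h=x_1^m+x_2^{m+1}+x_3^{m+2},\qquad m\ge3 .$$
Then $\theta$ is non singular and
$\theta\wedge d\theta=h\,dx_1\wedge dx_2\wedge dx_3$. Along any smooth curve
through the origin, exactly one monomial of $h$ has minimal order, so $h$ does
not vanish identically there. If $v\theta$ is $w$-polynomial of degree $d$ in
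some coordinates, then $v^2\,\theta\wedge d\theta$ has degree $\le2d$. Along the
$w$-axis it is non-zero and has order $\ge m$. Hence $d\ge m/2$.

We turn to the case $p=q=2$. Let $\Theta$ define $\mathcal D$. By
Theorem~\ref{T:mult}, we may assume that $\mathcal D$ is not integrable. Take
holomorphic vector fields $V_1,V_2$ spanning $\mathcal D$ at generic points, and
put
$$\theta=\det(V_1,V_2,[V_1,V_2],\,\cdot\,)\not\equiv0 .$$
Choose coordinates for $\theta$ as above, the axis being also not contained in
the zero set of $\Theta$. Near $C$ we have
$\ker\theta=\mathcal D+[\mathcal D,\mathcal D]$, and $\rho$ is $0$ or $1$. In
both cases we write $z=(x,y,t)\in\C^3$.

The form $d\theta$ vanishes on $\mathcal D$. So, if $\rho=1$, then $\mathcal D$
contains the characteristic line field of $\theta$. Along the punctured axis, the
plane $dz(\mathcal D)$ depends meromorphically on $w$. By a further change
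$z\mapsto B(w)z$, we may assume that this plane is $\{dx=0\}$. When $\rho=1$, we
take for $B$ an element of $\mathrm{SL}_2(\C\{w\})$ acting on $(x,y)$, which
preserves $\kappa$. Lemma~\ref{L:darboux} now gives coordinates near $C$ in which
$$\mathcal D=\{\alpha_0=0,\ dx=\tau\,dy+\sigma\,dt\},\qquad
\alpha_0=dw+\rho\,w^{e}x\,dy,$$
where $e\in\mathbb Z$ and the functions $\tau,\sigma$ vanish on $C$.

If $\rho=1$, then $\partial_t\in\mathcal D$, so $\sigma=0$. If $\rho=0$, we get
$\sigma=0$ by replacing $x$ with the first integral of
$\partial_t+\sigma\partial_x$ which equals $x$ on $\{t=0\}$; this change is
tangent to the identity along $C$. Thus $\mathcal D$ is spanned by $\partial_t$
and $\partial_y+\tau\partial_x-\rho w^ex\,\partial_w$. Their bracket is
$(\partial_t\tau)\,\partial_x$, so $\partial_t\tau$ does not vanish on $C$. Let
$l$ be its winding number, and replace $t$ by $w^{-l}\tau$.

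The composition $\Phi\in G$ of the changes made near $C$ is admissible, since
$A_\Phi$ is triangular with diagonal $(1,1,w^{-l}\partial_t\tau)$. For each
$j\in\mathbb Z$ we have
$$\Theta=u\,\Phi^*\big(w^j\,\alpha_0\wedge(dx-w^lt\,dy)\big)$$
with $u$ non vanishing. We choose $j$ so that $u$ has winding number zero, and
Proposition~\ref{P:transfer} concludes.

\section{Obstructions to further preparation}\label{S:sharp}

We now prove Theorem~\ref{T:sharp} and the remaining implication of
Theorem~\ref{T:dist}.

\begin{proof}[Proof of Theorem~\ref{T:sharp}(1)]
On $\C^{p+1}\times\C^{q-1}$, consider
$$\Theta=\Big(\big(x_0^{\nu+1}-h(y)\big)dx_0+\sum_{i=1}^px_i^\nu\,dx_i\Big)
\wedge dy,\qquad h=\sum_{j=1}^{q-1}y_j^{a_j},$$
where $a_j=(\nu+1)(q+j)+1$. This form can be written $df\wedge dy$, so it defines
a foliation, of multiplicity $\nu$. Its zero set is
$$\{x_1=\cdots=x_p=0,\ x_0^{\nu+1}=h(y)\}.$$

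This set contains no smooth curve through the origin. This is clear if $q=1$.
If $q\ge2$, then along such a curve $x_0$ would have order $\ge2$, so some $y_j$
would have order $1$. Take the least such $j$. Since $a_{q-1}<2a_1$, the function
$h$ would have order exactly $a_j$, which is not a multiple of $\nu+1$.

Consequently, in any coordinates, some coefficient of a defining form does not
vanish identically on the $w$-axis. It has order $\ge\nu$ there, so it cannot be
a $w$-polynomial of degree $<\nu$.
\end{proof}

The other two statements rest on counting jets. In dimension $N$, let
$\delta(d)=\binom{N+d}{N}$ be the dimension of the space of $d$-jets of
functions. Consider a Banach space of bounded holomorphic maps on the unit
polydisc. The $d$-jet map is linear, continuous and onto its finite dimensional
image. So the preimage of a proper algebraic subset of this image is closed and
nowhere dense. Suppose that for each $m$ there is $d$ such that the germs which
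can be made polynomial of degree $\le m$ have their $d$-jets in a proper
algebraic subset. By Baire's Theorem, the germs which cannot be made polynomial
of any degree are then dense.

\begin{proof}[End of the proof of Theorem~\ref{T:dist}]
We adapt the classical count of functional moduli for distributions
\cite[Chapter~6]{Mo}. Let $N=p+q<pq$. The $d$-jets of non singular distributions
form an irreducible variety of dimension $pq\,\delta(d)$. Those defined by
$w$-polynomial forms of degree $\le m$ form a constructible set of dimension
$O(d^{N-1})$. Changes of coordinates act through their $(d+1)$-jets, which form
a group of dimension $N\delta(d)+O(d^{N-1})$. For large $d$, the union of the
orbits meeting that set therefore lies in a proper algebraic subset. Baire's
Theorem, applied to systems $d\eta=P(x,\eta)\,dx$ with $P$ a bounded holomorphic
$q\times p$ matrix, gives a distribution which cannot be prepared.
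\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}(2)]
We first treat $p=1$, in dimension $N=q+1$. Contraction with the volume form
turns $q$-forms into vector fields. The $d$-jets of vector fields of order $\ge2$
form a space of dimension $N\delta(d)-O(1)$, on which changes of coordinates and
units act. Let $X$ have order exactly $2$. The tangent space to its orbit
consists of the $d$-jets of the vector fields
$$[V,X]+aX,\qquad V(0)=0 .$$
Such a jet depends only on the $(d-1)$-jet of $V$ and on the $(d-2)$-jet of $a$.
It vanishes for the pairs $(V,a)=(bX,X(b))$, whose jets span a space of dimension
at least $\delta(d-3)$. So the orbit has codimension at least
\begin{multline*}
N\big(\delta(d)-\delta(d-1)\big)-\big(\delta(d-2)-\delta(d-3)\big)-O(1)\\
=\frac{N-1}{(N-1)!}\,d^{N-1}+O(d^{N-2}).
\end{multline*}
On the other hand, the jets which are polynomial of degree $\le m$ in two given
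variables form a space of dimension $O(d^{N-2})$. For large $d$, the orbits of
fields of order $2$ which meet this space lie in a proper algebraic subset.
Moreover, the fields whose quadratic part has an isolated zero form a non-empty
open set. Baire's Theorem thus provides a $q$-form $\omega$ on $(\C^{q+1},0)$,
with an isolated zero, no unit multiple of which is polynomial in two variables
in any coordinates.

Now let $p\ge2$ and $N=p+q$. Choose linear forms $\ell_{ij}$ on $\C^N$, for
$0\le i\le q$ and $1\le j\le N$, any $N$ of which are independent. Put
$$\pi=\Big(\prod_j\ell_{0j},\ \ldots,\ \prod_j\ell_{qj}\Big):
(\C^N,0)\to(\C^{q+1},0).$$
The map $\pi$ vanishes on each subspace
$S=\{\ell_{0j_0}=\cdots=\ell_{qj_q}=0\}$, which has dimension $p-1\ge1$, and it is
a submersion at generic points of $S$. Let $\Theta$ be the quotient of
$\pi^*\omega$ by the greatest common divisor of its coefficients. It defines a
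foliation of codimension $q$.

Suppose that $v\Theta$, with $v$ a unit, is polynomial in $\zeta_1,\zeta_2$ for
some coordinates $(\zeta_1,\ldots,\zeta_N)$. Let $E\subset T_0\C^N$ be spanned by
$\partial_{\zeta_1},\ldots,\partial_{\zeta_{q+1}}$. For each $i$, the forms
$\ell_{ij}$ span the dual of $\C^N$. We can therefore choose $j_0,\ldots,j_q$
successively so that the $\ell_{ij_i}$ are independent on $E$. The corresponding
$S$ is transverse to $E$. Take a generic point $a\in S$ near the origin, and the
slice
$$\Sigma=\{\zeta_i=\zeta_i(a)\ \text{ for }i>q+1\}.$$
Then $\pi:(\Sigma,a)\to(\C^{q+1},0)$ is a biholomorphism. Near $a$, the zero set
of $\pi^*\omega$ is $S$, which has codimension $\ge2$; so $\Theta$ and
$\pi^*\omega$ differ by a unit there. Hence the restriction of $v\Theta$ to
$(\Sigma,a)$ is a unit multiple of $\omega$, written in other coordinates. It is
polynomial in $\zeta_1,\zeta_2$, which contradicts the choice of $\omega$.
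\end{proof}

\end{document}
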